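\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Hp}{\mathcal{H}_p}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Non-vanishing of $\mathcal{L}$-invariants]{Non-vanishing of $\mathcal{L}$-invariants for a positive proportion of newforms}
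\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform of even weight $k\geq 2$ on $\Gamma_0(pN)$, where $p$ is a prime not dividing $N$. The $\mathcal{L}$-invariant of $f$ at $p$ is conjectured to be non-zero, as is known when $f$ corresponds to an elliptic curve. We prove that, for every $p$, every $k$ and either sign of $a_p$, the conjecture holds for a positive proportion of the newforms of level $pN$, as soon as $N$ is square-free and large. In weight two the proportion is at least an absolute constant times $p^{-1/2}$.

The proof uses no transcendence theory. It bounds from below the rank of Teitelbaum's $\mathcal{L}$-operator for any cocompact lattice of $\mathrm{PGL}_2(\mathbb{Q}_p)$ whose quotient graph has few short cycles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime, let $k\geq 2$ be an even integer and let $N\geq 1$ be prime to $p$. Fix embeddings of $\bar\Q$ into $\C$ and $\C_p$, and write $\log$ for the branch of the $p$-adic logarithm with $\log p=0$. A newform $f\in S_k(\Gamma_0(pN))$ satisfies $a_p(f)=wp^{k/2-1}$ for some sign $w$. If $\chi$ is a Dirichlet character of conductor prime to $pN$ with $\chi(p)=w$, the $p$-adic $L$-function $L_p(f,\chi,s)$ has a trivial zero at $s=k/2$, and
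\begin{equation}\label{ezc}
L_p'(f,\chi,k/2)=\LL(f)\cdot L^{alg}(f,\chi),
\end{equation}
where $L^{alg}(f,\chi)$ is the algebraic part of the corresponding complex central value. This formula was conjectured in \cite{MTT} and proved in weight two by Greenberg and Stevens \cite{GS}; see \cite{BDI} for higher weights and for the history of the subject. The factor $\LL(f)\in\C_p$ is the \emph{$\LL$-invariant} of $f$. We shall work with the definition of Teitelbaum \cite{Te}, which is known to agree with that of Fontaine and Mazur (cf.\,\cite{IS}, \cite{BDI}).

One expects that $\LL(f)$ never vanishes (cf.\,\cite{MTT}, \cite{Gr}). By \eqref{ezc}, this is what it takes for the trivial zero to be simple when $L^{alg}(f,\chi)\neq 0$. It also amounts to saying that $a_p$ has non-zero derivative at $f$ along the $p$-adic family through $f$.

The best understood example is that of a form of weight two with rational coefficients. Then $\LL(f)=\log q/\ord_p q$, where $q$ is the Tate period of an elliptic curve, and $\LL(f)\neq0$ because $q$ is transcendental, by the theorem of Barr\'e-Sirieix, Diaz, Gramain and Philibert \cite{BDGP}. For a general form of weight two, $\LL(f)$ is a linear combination with algebraic coefficients of the logarithms of several periods, and no known transcendence theorem applies to it. In higher weight there are no such periods at all.

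More is known when $N$ is fixed and $k$ grows. Following computations such as those of Gr\"af \cite{Gf}, Bergdall and Pollack \cite{BP} proposed a law for the distribution of the valuations of $\LL$-invariants. An \cite{An} proved it for $p\geq 11$ and for residual representations which are irreducible, locally reducible at $p$ and very generic; in particular almost all the forms of large weight with such a residual representation have $\LL(f)\neq 0$. For small weights, the work of Breuil and M\'ezard \cite{BM} sometimes allows one to read off that $\LL(f)\neq0$ from the residual representation. We are not aware of an earlier result covering a positive proportion of the newforms of a given weight.

The purpose of this article is to obtain such a result. Let $\mathcal{F}_k^w(N)$ denote the set of newforms in $S_k(\Gamma_0(pN))$ with $a_p=wp^{k/2-1}$, and put
\begin{equation}\label{rho}
\rho(p,k,w):=\liminf_{N\to\infty}\ \frac{\#\{f\in\mathcal{F}_k^w(N):\LL(f)\neq 0\}}{\#\mathcal{F}_k^w(N)},
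\end{equation}
where $N$ runs over the square-free integers prime to $p$. Our main result, Theorem \ref{main}, asserts that
\[
\rho(p,k,w)>0\quad\text{for all }p,\,k,\,w,\qquad\text{and}\qquad
\rho(p,2,w)\geq\frac{2}{\pi\sqrt{p+1}}-\frac{5}{p+1}.
\]
There is no hypothesis on the fields of coefficients or on the residual representations, and $p=2$ is allowed. The proportions we obtain are small (a little over $2\%$ for $p=251$ and $k=2$), and we do not prove the conjecture for all $f$, or for almost all $f$.

In \S\ref{S2} we recall the theory of $p$-adic integration on the Bruhat-Tits tree. In its terms, $\LL(f)$ vanishes when the harmonic cocycle of $f$ has an equivariant primitive. We therefore need to show that the cocycles with this property form a subspace of large codimension. This is the content of Theorem \ref{rank}, in which the discrete group need not be arithmetic. The property of the integrals that we exploit is that, to a fixed $p$-adic precision, they only depend on the values of the cocycle near the path of integration.

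Weight two, which is treated in \S\ref{S3}, is the delicate case. A non-zero cocycle of weight two cannot decay at infinity, so that there are no test vectors concentrated near one vertex. We construct instead two large families of cycles with disjoint supports, between which the period pairing can be computed to first order. We do this in two ways: one works for every $p$, and the other gives the bound of order $p^{-1/2}$. In higher weight decaying cocycles do exist, and the argument of \S\ref{S4} is shorter. In \S\ref{S5} we apply Theorem \ref{rank} to newforms and to period matrices of Mumford curves.

\section{Harmonic cocycles and $p$-adic integration}\label{S2}

\subsection{The tree and its cocycles}

Put $G:=\mathrm{PGL}_2(\Q_p)$ and normalize the absolute value of $\C_p$ by $|p|=1/p$. Let $\mathcal{T}$ be the Bruhat-Tits tree of $G$. We identify its set of vertices $\mathcal{V}$ with the set of discs $a+p^j\Z_p\subset\Q_p$, and write $v_*$ for $\Z_p$. An oriented edge $e$ has a source $e^-$, a target $e^+$ and an opposite edge $\bar e$; the ends leaving through $e$ form a compact open subset $U_e\subset\PP^1(\Q_p)$. Let $e_*$ be the edge with $U_{e_*}=\Z_p$.

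Let $\Hp:=\C_p\setminus\Q_p$, with its $G$-equivariant reduction map to $\mathcal{T}$. The points of $\Hp^0:=\Q_{p^2}\setminus\Q_p$ reduce to vertices: $z\in\Hp^0$ reduces to $a+p^j\Z_p$ if and only if $(z-a)/p^j$ is integral with residue outside $\F_p$.

Set $n:=k-2$ and $m:=n/2$. Let $\mathcal{A}_n$ be the space of $\C_p$-valued functions on $\PP^1(\Q_p)$ which are locally analytic except for a pole of order at most $n$ at $\infty$. It has a right action of $G$,
\[
(\varphi|g)(t):=\frac{(ct+d)^n}{(ad-bc)^m}\,\varphi\Big(\frac{at+b}{ct+d}\Big),\qquad g=\begin{pmatrix}a&b\\c&d\end{pmatrix},
\]
which preserves the subspace $\mathbf{P}_n$ of polynomials of degree at most $n$. Let $\mathbf{V}_n$ be the dual of $\mathbf{P}_n$, with the action $(g\xi)(P):=\xi(P|g)$ and the norm $|\xi|:=\max_i|\xi(t^i)|$.

\begin{definition}
A \emph{harmonic cocycle} of weight $k$ is a $\mathbf{V}_n$-valued function $c$ on the oriented edges such that $c(\bar e)=-c(e)$ for all $e$ and $\sum_{e^-=v}c(e)=0$ for all $v$. We set
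\[
(gc)(e):=g\,c(g^{-1}e),\qquad \|c\|:=\sup_{g\in G}|(gc)(e_*)|,
\]
and write $\mathcal{D}$ for the space of harmonic cocycles with $\|c\|<\infty$.
\end{definition}

This norm is ultrametric and $G$-invariant. When $k=2$ it is simply $\sup_e|c(e)|$.

\subsection{Distributions and line integrals}

The following is Teitelbaum's form of the theorem of Amice-V\'elu and Vishik; cf.\,\cite[Prop.\,9]{Te} and \cite[\S2.3]{DT}.

\begin{proposition}\label{AVV}
Let $\varphi\in\mathcal{A}_n$. For $j\geq 1$, let $e$ run over the edges pointing away from $v_*$ with $\dist(v_*,e^+)=j$, and let $P_e\in\mathbf{P}_n$ agree with $\varphi$ to order $n$ at some point of $U_e$. As $j\to\infty$ the sums $\sum_ec(e)(P_e)$ converge, uniformly for $c$ in the unit ball of $\mathcal{D}$, to a limit $\mu_c(\varphi)$ independent of the choices. One has
\[
\mu_c(P\cdot 1_{U_e})=c(e)(P)\quad (P\in\mathbf{P}_n),\qquad \mu_{gc}(\varphi)=\mu_c(\varphi|g).
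\]
\end{proposition}

The uniformity comes from the bound $|c(e)((t-a)^i)|\leq\|c\|\,p^{-j(i-m)}$ for $U_e=a+p^j\Z_p$ and $0\leq i\leq n$, which shows that consecutive sums differ by $O_\varphi(\|c\|\,p^{-j(m+1)})$. Note that $\mu_c$ kills $\mathbf{P}_n$. When $k=2$ it is a measure of total mass zero, bounded by $\|c\|$.

For $z,z'\in\Hp$ define $I_c(z,z')\in\mathbf{V}_n$ by
\[
I_c(z,z')(P):=\mu_c\Big(P(t)\log\frac{t-z'}{t-z}\Big).
\]
Up to sign, this is the Coleman integral from $z$ to $z'$ of $P$ times the rigid analytic form with residues $c$ (cf.\,\cite{Te}); in particular it is continuous in $z'$. A M\"obius transformation changes the logarithm above by a constant, whence (cf.\,also \cite[\S3.2]{RS})
\begin{equation}\label{equiv}
I_c(z,z')+I_c(z',z'')=I_c(z,z''),\qquad I_{gc}(gz,gz')=g\,I_c(z,z').
\end{equation}

\subsection{Equivariant primitives}

Let $\Gamma\subset G$ be a discrete cocompact subgroup, possibly with torsion, and let $\eps:\Gamma\to\{\pm1\}$ be a character. Write $S_k(\Gamma,\eps)$ for the space of harmonic cocycles with $\gamma c=\eps(\gamma)c$ for all $\gamma\in\Gamma$. By cocompactness it is a finite dimensional subspace of $\mathcal{D}$.

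\begin{definition}
A \emph{primitive} of $c\in S_k(\Gamma,\eps)$ is a function $F:\Hp\to\mathbf{V}_n$ such that $F(z')-F(z)=I_c(z,z')$. It is \emph{equivariant} if $F(\gamma z)=\eps(\gamma)\,\gamma F(z)$ for all $\gamma\in\Gamma$. We let $S_k^0(\Gamma,\eps)$ be the subspace of cocycles admitting an equivariant primitive, and put
\[
r_k(\Gamma,\eps):=\dim S_k(\Gamma,\eps)-\dim S_k^0(\Gamma,\eps).
\]
\end{definition}

Fix $z_0\in\Hp^0$. The primitives of $c$ are the functions $\xi+I_c(z_0,z)$ with $\xi\in\mathbf{V}_n$. Hence, by \eqref{equiv}, $S_k^0(\Gamma,1)$ is the kernel of the period map
\begin{equation}\label{kappa}
\kappa^{\log}:S_k(\Gamma,1)\longrightarrow H^1(\Gamma,\mathbf{V}_n),\qquad c\longmapsto[\gamma\mapsto I_c(z_0,\gamma z_0)].
\end{equation}

\begin{definition}
A vertex $v$ is \emph{$R$-free} if $\dist(v,\gamma v)>R$ for all $\gamma\neq1$ in $\Gamma$. We write $h$ for the number of $\Gamma$-orbits of vertices, and $h_R$ for the number of orbits of vertices which are not $R$-free.
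\end{definition}

There are at most $(p+1)h$ orbits of oriented edges, and at most $(p+1)h_1$ of them are stable under $e\mapsto\bar e$. Therefore
\begin{equation}\label{dim}
\dim S_k(\Gamma,\eps)\leq\tfrac12(k-1)(p+1)(h+h_1).
\end{equation}
The next theorem says that $r_k(\Gamma,\eps)$ has the same order of magnitude when most vertices are free. Its proof occupies \S\ref{S3} and \S\ref{S4}.

\begin{theorem}\label{rank}
Let $\Gamma$ and $\eps$ be as above.
\begin{enumerate}
\item[(i)] If $h_{74}\leq h/2$, then $r_2(\Gamma,\eps)\geq 10^{-7}p^{-8}\,h$.
\item[(ii)] If $p$ is odd, then $r_2(\Gamma,\eps)\geq\big(\frac{\sqrt{p+1}}{\pi}-\frac52\big)h-(p+1)h_4$.
\item[(iii)] If $k\geq4$, there is an integer $R$, depending only on $p$ and $k$, such that $r_k(\Gamma,\eps)\geq(h-h_R)/3p^R$.
\end{enumerate}
\end{theorem}

We shall use several times that a ball of radius $R$ in $\mathcal{T}$ has at most $3p^R$ vertices.

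\section{Cocycles of weight two}\label{S3}

Throughout this section $k=2$, so that cocycles and their primitives take values in $\C_p$.

\subsection{Crosses}

We begin by making precise the local nature of the line integrals.

\begin{lemma}\label{local}
Let $z,z'\in\Hp^0$ reduce to $v,v'$. If $c\in\mathcal{D}$ vanishes on every edge whose two ends lie within distance $4$ of the segment $[v,v']$, then $|I_c(z,z')|\leq p^{-3}\|c\|$.
\end{lemma}

\begin{proof}
By additivity we may assume $\dist(v,v')\leq1$. The sets $U_e$, for $e$ pointing away from $v$ with $\dist(v,e^+)=4$, form a partition of $\PP^1(\Q_p)$ and have measure zero. It thus suffices to check that $\log\frac{t-z'}{t-z}$ varies by at most $p^{-3}$ on each of them. After a change of coordinate, $v=\Z_p$ and $U_e=p^4\Z_p$. Then $|z|=1$ and $|z'|\geq1/p$, so that for $t,t'\in U_e$
\[
\Big|\frac{(t-z')(t'-z)}{(t-z)(t'-z')}-1\Big|=\frac{|t-t'|\,|z'-z|}{|z'|}\leq p^{-3}.
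\]
The lemma follows, because $|\log(1+x)|=|x|$ whenever $|x|\leq p^{-2}$.
\end{proof}

Fix an integer $R\geq3$. Consider the four vertices
\[
p^3\Z_p,\qquad p^{-3}\Z_p,\qquad 1+p^3\Z_p,\qquad 1+p^2+p^3\Z_p,
\]
which lie at distance $3$ from $v_*$. Let $\Sigma_1,\dots,\Sigma_4$ be the sets of vertices at distance $R$ from $v_*$ which are reached through the first, \dots, the fourth of them. Each $\Sigma_j$ has $p^{R-3}$ elements.

\begin{definition}
A \emph{cross} at $g\in G$ is a pair of segments $\alpha=[ga_2,ga_1]$, $\beta=[ga_3,ga_4]$ with $a_j\in\Sigma_j$. A family of crosses $(\alpha_i,\beta_i)$, $1\leq i\leq s$, is \emph{separated} if $\dist(\gamma\alpha_j,\beta_i)>4$ for all $i,j$ and $\gamma\in\Gamma$, except when $j=i$ and $\gamma=1$.
\end{definition}

The two segments of a cross are at distance $2$ from each other, the point of $\alpha$ closest to $\beta$ being $gv_*$.

\begin{proposition}\label{crosses}
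Let $(\alpha_i,\beta_i)$, $1\leq i\leq s$, be a separated family of crosses. Let $H,H'\subset\Gamma\backslash\mathcal{V}$ contain the orbits of the ends of all the $\alpha_i$ and of all the $\beta_i$, respectively. Then
\[
r_2(\Gamma,\eps)\geq s-\#H-\#H'.
\]
\end{proposition}

\begin{proof}
Let $[\alpha]$ be the function equal to $1$ on the edges of the oriented segment $\alpha$, to $-1$ on their opposites, and to $0$ elsewhere. For $y\in\C_p^s$ put $|y|:=\max_i|y_i|$ and
\[
c_y:=\sum_{i=1}^s\sum_{\gamma\in\Gamma}\eps(\gamma)\,y_i\,[\gamma\alpha_i].
\]
The sum is locally finite, its values are bounded by $|y|$, and $\gamma c_y=\eps(\gamma)c_y$. By separation, the values of $c_y$ on the edges of $\alpha_i$ closest to $\beta_i$ are $\pm y_i$, so $y\mapsto c_y$ is injective. The function $c_y$ is harmonic at every vertex whose orbit is not in $H$, and harmonicity on an orbit is one linear condition. Hence the space $W$ of those $y$ for which $c_y\in S_2(\Gamma,\eps)$ has dimension at least $s-\#H$. It remains to show that
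\[
W^0:=\{y\in W:c_y\in S_2^0(\Gamma,\eps)\}
\]
has dimension at most $\#H'$.

Choose equivariant primitives $F_y$ of $c_y$ depending linearly on $y\in W^0$. For each orbit in $H'$ choose one point of $\Hp^0$ reducing to a vertex in it. If $\dim W^0>\#H'$, there is $y\neq0$ in $W^0$ such that $F_y$ vanishes at all the chosen points, hence at their $\Gamma$-translates. Take $i$ with $|y_i|=|y|$. There are then points $z,z'\in\Hp^0$, reducing to the two ends of $\beta_i$, with $I_{c_y}(z,z')=0$.

We compute this integral in the coordinate in which $(\alpha_i,\beta_i)$ is a cross at $1$. Let $c_0$ be the cocycle of the measure $\delta_0-\delta_\infty$, which is supported on the line joining $\infty$ to $0$. Within distance $4$ of $\beta_i$ this line coincides with $\alpha_i$, and no other $\gamma\alpha_j$ is present. Lemma \ref{local} therefore applies to $c_y-y_ic_0$ and gives
\[
|y_i\,I_{c_0}(z,z')|\leq p^{-3}|y|.
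\]
On the other hand $z\equiv1$ and $z'\equiv1+p^2$ modulo $p^3$, so $I_{c_0}(z,z')=\log(z'/z)$ has absolute value $p^{-2}$. This is a contradiction.
\end{proof}

\subsection{A random family of crosses}

In order to use Proposition \ref{crosses} we need many crosses which share their ends and otherwise keep apart. A random choice provides them.

\begin{proof}[Proof of Theorem \ref{rank} (i)]
Let $R$ be the least integer with $p^{R-10}\geq3\cdot10^7$ and put $\eta:=3p^{3-R}$. Then $R\leq35$ and $10^{-7}p^{-8}<\eta<1/10$. For each orbit $x$ of $74$-free vertices choose $g_x\in G$ with $g_xv_*\in x$.

Form three random subsets of $\Gamma\backslash\mathcal{V}$, all choices being independent: each orbit belongs to $H$ with probability $\eta$ and to $H'$ with probability $\eta$, and each $74$-free orbit belongs to $X$ with probability $10\eta$. Call $x\in X$ \emph{good} if the following two conditions hold.
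\begin{enumerate}
\item[(a)] Each of $g_x\Sigma_1$, $g_x\Sigma_2$ contains a vertex with orbit in $H$, and each of $g_x\Sigma_3$, $g_x\Sigma_4$ contains a vertex with orbit in $H'$.
\item[(b)] There is no triple of vertices $(b,u,a)$ with
\begin{equation}\label{triple}
b\in g_x\Sigma_3\cup g_x\Sigma_4,\qquad\dist(u,a)=R,\qquad\dist([u,a],[g_xv_*,b])\leq4,
\end{equation}
whose orbits lie in $H'$, in $X\setminus\{x\}$ and in $H$, respectively.
\end{enumerate}

Condition on $x\in X$. As $2R\leq74$, the vertices of $g_x\Sigma_j$ lie in distinct orbits. So (a) fails with probability at most $4(1-\eta)^{p^{R-3}}\leq4e^{-3}<1/5$.

As for (b), there are $2p^{R-3}$ choices for $b$. At most $3(R+1)p^4$ vertices lie within distance $4$ of $[g_xv_*,b]$, and each of them lies on $(R+1)(p+1)p^{R-1}\leq2(R+1)p^R$ oriented segments of length $R$. Thus at most $12(R+1)^2p^{2R+1}$ triples satisfy \eqref{triple}. Since $H'$, $X$ and $H$ are independent, each triple has the stated orbits with probability at most $10\eta^3$, even if some of these orbits coincide. Hence (b) fails with probability at most
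\[
3240\,(R+1)^2p^{10-R}\leq\frac{3240\cdot36^2}{3\cdot10^7}<\frac15.
\]

The number $s$ of good orbits therefore has expectation at least $\frac35\cdot10\eta\cdot\frac h2=3\eta h$, while $\#H+\#H'$ has expectation $2\eta h$. Fix an outcome with $s-\#H-\#H'\geq\eta h$. For each good $x$, use (a) to choose a cross $(\alpha_x,\beta_x)$ at $g_x$ whose ends have their orbits in $H$ and $H'$ as required by Proposition \ref{crosses}.

This family is separated. Indeed, if $x'\neq x$, then $\gamma\alpha_{x'}$ is the union of two segments $[u,a]$ with $u=\gamma g_{x'}v_*$, and (b) applies. If $x'=x$ and $\gamma\neq1$, then $\dist(\gamma\alpha_x,\beta_x)>74-2R\geq4$. We conclude that $r_2(\Gamma,\eps)\geq\eta h$.
\end{proof}

\subsection{The period pairing to first order}\label{S33}

Assume for the rest of the section that $p$ is odd. We now replace the two sparse families of segments by two subgraphs which together contain nearly all the vertices.

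Let $A\sqcup B$ be a $\Gamma$-invariant partition of the set of $2$-free vertices. These vertices have trivial stabilizers, and their orbits span a graph without loops or multiple edges. Let $M_A$ be the $\Z_p$-module of $\Z_p$-valued cocycles in $S_2(\Gamma,\eps)$ which are supported on edges with both ends in $A$. The space $\bar M_A:=M_A/pM_A$ embeds in the space of $\F_p$-valued functions on edges. Define $M_B$ and $\bar M_B$ similarly.

Call an edge $e$ a \emph{bridge} if $e^-\in B$ and $e^+\in A$, and let $\mathcal{C}$ be a set of representatives for the orbits of bridges. Given any edge $e$, we can choose a coordinate in which $e^-=\Z_p$ and $e^+=p\Z_p$. The edges other than $\bar e$ with source $e^+$, and the edges other than $e$ with source $e^-$, are then the $e_u$ and the $e^u$ given by
\begin{equation}\label{coord}
U_{e_u}=pu+p^2\Z_p,\qquad U_{e^u}=\{t:1/t\in u+p\Z_p\},\qquad u=0,\dots,p-1.
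\end{equation}
Fix such a coordinate for each $e\in\mathcal{C}$, and transport it by $\Gamma$ to the other bridges. For cocycles $c,c'$ of norm at most $1$ define the \emph{moments}
\[
m_e(c):=\sum_u u\,c(e_u),\qquad m'_e(c'):=\sum_u u\,c'(e^u),
\]
regarded as elements of the residue field $\bar\F_p$.

\begin{lemma}\label{congruence}
Let $c\in S_2^0(\Gamma,\eps)$ be supported on edges with both ends in $A$, with $\|c\|\leq1$. Then
\[
\sum_{e\in\mathcal{C}}m_e(c)\,m'_e(c')=0\qquad\text{for all }c'\in M_B.
\]
\end{lemma}

\begin{proof}
Let $F$ be an equivariant primitive of $c$. For each edge $b$ with both ends in $B$ choose, $\Gamma$-equivariantly, a point $z_b=z_{\bar b}\in\Hp$ reducing to the midpoint of $b$. For $v\in B$ put
\[
T_v:=\sum_{b^-=v}c'(b)F(z_b).
\]
The function $b\mapsto c'(b)F(z_b)$ is $\Gamma$-invariant and changes sign with the orientation, so $\sum_{v\in\Gamma\backslash B}T_v=0$. Since $c'$ is harmonic,
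\[
T_v=\sum_{e^-=v}\int_{U_e}\psi_v\,d\mu_c,\qquad\text{where}\quad\psi_v(t):=\sum_{b^-=v}c'(b)\log(t-z_b).
\]

Let $e$ be any edge with source $v$. A change of coordinate modifies $\psi_v$ by a constant, and $\mu_c(U_e)=0$ because $v\notin A$. We may thus compute the integral over $U_e$ in a coordinate as in \eqref{coord}. There $|z_b|\geq p^{-1/2}$ for all $b$ with source $v$, so $\psi_v$ varies by at most $p^{-3/2}$ on each $U_{e_u}$. As $\sum_uc(e_u)=0$, we obtain
\[
\int_{U_e}\psi_v\,d\mu_c\equiv\sum_uc(e_u)\big(\psi_v(pu)-\psi_v(0)\big)\pmod{p^{3/2}}.
\]
The right hand side is zero unless $e$ is a bridge. In that case every $b$ with source $v$ is of the form $e^j$, and $1/z_b\equiv j$ modulo $p^{1/2}$. Since $p$ is odd,
\[
\psi_v(pu)-\psi_v(0)=\sum_{b^-=v}c'(b)\log(1-pu/z_b)\equiv-pu\sum_jj\,c'(e^j)\pmod{p^{3/2}}.
\]
Hence $-T_v/p$ is integral and reduces to the sum of $m_e(c)m'_e(c')$ over the bridges with source $v$. Summing over $v\in\Gamma\backslash B$ proves the lemma.
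\end{proof}

For $v\in A\sqcup B$, let $i_v$ and $o_v$ be the numbers of neighbours of $v$ lying in the same part and in the other part, and put $x_v:=i_v-o_v$. Given a total order on $\Gamma\backslash(A\sqcup B)$, let $b_v$ be the number of neighbours in the same part which precede $v$. Write $y_+:=\max(y,0)$.

\begin{proposition}\label{partition}
For every partition and every total order as above,
\[
r_2(\Gamma,\eps)\geq\sum_{v\in\Gamma\backslash(A\sqcup B)}\Big(\frac{x_v}2-1-(x_v-1-b_v)_+\Big).
\]
\end{proposition}

\begin{proof}
Let $\mathbf{m}:\bar M_A\to\F_p^{\mathcal{C}}$ and $\mathbf{m}':\bar M_B\to\F_p^{\mathcal{C}}$ be given by the moments, and let $r$ be the rank of the pairing $\mathbf{m}(c)\cdot\mathbf{m}'(c')$. The unit ball of $S_2^0(\Gamma,\eps)\cap(M_A\otimes\C_p)$ reduces to a subspace of $\bar M_A\otimes\bar\F_p$ of the same dimension, which lies in the left kernel of the pairing by Lemma \ref{congruence}. Therefore
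\[
r_2(\Gamma,\eps)\geq r\geq\dim\bar M_A+\dim\bar M_B-\#\mathcal{C}-\dim\ker\mathbf{m}-\dim\ker\mathbf{m}'.
\]
An element of $M_A$ is given by one value for each orbit of unoriented edges in $A$, subject to one relation for each orbit of vertices. Thus $\dim\bar M_A\geq\sum_{v\in\Gamma\backslash A}(i_v/2-1)$, and likewise for $B$, while $\#\mathcal{C}=\sum_vo_v/2$. By symmetry we are reduced to proving that
\begin{equation}\label{kernel}
\dim\ker\mathbf{m}\leq\sum_{v\in\Gamma\backslash A}(x_v-1-b_v)_+.
\end{equation}

Identify the edges with source $v\in A$ with the points of $\PP^1(\F_p)$. For $c\in\bar M_A$, let $\omega_v(c)$ be the differential on $\PP^1_{\F_p}$ which is regular away from these points and has at most simple poles at them, with residues given by $c$. If $e$ is a bridge with target $v$, the coordinate \eqref{coord} places $\bar e$ at $\infty$, and
\[
\omega_v(c)=\sum_u\frac{c(e_u)\,dX}{X-u}=\big(m_e(c)X^{-2}+O(X^{-3})\big)\,dX.
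\]
So for $c\in\ker\mathbf{m}$ the differential $\omega_v(c)$ vanishes at the $o_v$ points which lead to $B$.

Now impose the conditions $\omega_v(c)=0$ on $\ker\mathbf{m}$ one at a time, in the given order. When the turn of $v$ comes, $\omega_v(c)$ has poles only at $i_v-b_v$ prescribed points and zeros at $o_v$ other prescribed points. Such differentials form a space of dimension $(i_v-b_v-o_v-1)_+$, so the dimension drops by at most this amount. Once all the conditions are imposed we have $c=0$, which proves \eqref{kernel}.
\end{proof}

The last step is the elimination of vertices familiar from codes on graphs in the sense of Tanner \cite{Ta}.

\subsection{A random partition}

We need a partition in which a typical vertex has about $\sqrt{p}$ more neighbours in its own part than in the other. A gain of this order is classical for bisections of regular graphs \cite{Al}, and taking signs of a local Gaussian field is a standard way to achieve it (cf.\,e.g.\,\cite{Ly}).

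\begin{proof}[Proof of Theorem \ref{rank} (ii)]
Put $d:=p+1$. Attach independent standard Gaussian variables $\xi_v$ to the orbits of vertices, and set
\[
Y_v:=\sqrt d\,\xi_v+\sum_{\dist(u,v)=1}\xi_u.
\]
Place a $2$-free vertex $v$ in $A$ or $B$ according to the sign $s_v$ of $Y_v$. Independently, choose the total order uniformly at random.

Let $v$ be $4$-free. Then all its neighbours are $2$-free, and the vertices within distance $2$ of $v$ lie in distinct orbits. For distinct neighbours $u,u'$ of $v$, the correlation of $Y_v$ and $Y_u$ is $1/\sqrt d$, and that of $Y_u$ and $Y_{u'}$ is $1/2d$. If two centred jointly Gaussian variables have correlation $\theta\geq0$, the product of their signs has expectation $\frac2\pi\arcsin\theta$, which lies between $2\theta/\pi$ and $\theta$. Since $x_v=s_v\sum_us_u$, it follows that
\[
\mathbb{E}(x_v)\geq\frac{2\sqrt d}{\pi},\qquad\mathbb{E}(x_v^2)\leq d+\frac{d(d-1)}{2d}\leq\frac{3d}2.
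\]
Given the partition, $b_v$ is uniformly distributed on $\{0,\dots,i_v\}$, and $i_v=(d+x_v)/2$. The conditional expectation of $(x_v-1-b_v)_+$ is thus $0$ if $x_v\leq0$, and
\[
\frac{x_v(x_v-1)}{2(i_v+1)}\leq\frac{x_v^2}d
\]
otherwise. Hence the term of $v$ in Proposition \ref{partition} has expectation at least $\sqrt d/\pi-5/2$.

There are at most $h_4$ other terms, and each is at least $-d/2-1$. For some outcome the sum is therefore at least
\[
\Big(\frac{\sqrt d}\pi-\frac52\Big)(h-h_4)-\Big(\frac d2+1\Big)h_4\geq\Big(\frac{\sqrt d}\pi-\frac52\Big)h-d\,h_4.\qedhere
\]
\end{proof}

\section{Cocycles of higher weight}\label{S4}

In this section $k\geq4$, that is, $m\geq1$.

\subsection{A local obstruction}

Call a linear form $\lambda$ on $\mathcal{D}$ \emph{almost local} if it is a limit, in the operator norm, of finite linear combinations of the forms $c\mapsto c(e)(P)$. This property is stable under the action of $G$ and under limits in norm. If $\lambda$ is almost local and $(c_j)$ is a bounded sequence in $\mathcal{D}$, then
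\begin{equation}\label{weak}
c_j(e)\to c(e)\ \text{ for all }e\qquad\Longrightarrow\qquad\lambda(c_j)\to\lambda(c).
\end{equation}
By Proposition \ref{AVV}, the forms $c\mapsto I_c(z,z')(P)$ are almost local.

For $a\in\Q_p$ put $P_a:=(t-a)^n$, and let $\tau_a\in G$ be the map $t\mapsto a+p(t-a)$. Then $P_a|\tau_a=p^mP_a$, so \eqref{equiv} gives
\[
I_c(\tau_a^jz_0,\tau_a^{j+1}z_0)(P_a)=p^{jm}\,I_{\tau_a^{-j}c}(z_0,\tau_az_0)(P_a).
\]
As $m\geq1$ and $G$ acts isometrically, the limit $\lambda_a(c):=\lim_jI_c(z_0,\tau_a^jz_0)(P_a)$ exists and defines an almost local form. Set
\[
\lambda:=\sum_{a=0}^{n+1}w_a\lambda_a,\qquad w_a:=(-1)^a\binom{n+1}a,
\]
and note that $\sum_aw_aP_a=0$. The form $\lambda$ does not depend on $\Gamma$.

\begin{lemma}\label{obstruction}
If $c\in S_k^0(\Gamma,\eps)$, then $\lambda(g^{-1}c)=0$ for all $g\in G$.
\end{lemma}

\begin{proof}
Let $F$ be an equivariant primitive and put $\Phi(g):=g^{-1}F(gz_0)$. This function is continuous and satisfies $\Phi(\gamma g)=\eps(\gamma)\Phi(g)$, so it is bounded on $G$. By \eqref{equiv},
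\[
p^{jm}\,\Phi(g\tau_a^j)(P_a)-\Phi(g)(P_a)=I_{g^{-1}c}(z_0,\tau_a^jz_0)(P_a).
\]
Letting $j\to\infty$ we find $\lambda_a(g^{-1}c)=-\Phi(g)(P_a)$. Now multiply by $w_a$ and sum over $a$.
\end{proof}

\begin{lemma}\label{test}
There exists $\nu\in\mathcal{D}$ such that $\lambda(\nu)\neq0$ and, for every edge $e$, $(g\nu)(e)\to0$ as $g\to\infty$ in $G$.
\end{lemma}

\begin{proof}
On $\Q_p\setminus\{0,\dots,n+1\}$ consider the function
\[
\varphi(t):=\sum_aw_a(t-a)^n\log(t-a).
\]
Its derivative of order $n+1$ is $n!\sum_aw_a/(t-a)\neq0$, so $\varphi$ is not a polynomial of degree at most $n$. Some divided difference of $\varphi$ of order $n+1$ is therefore non-zero. In other words, there are points $t_0,\dots,t_{n+1}$ in its domain and constants $y_i$ such that $\sum_iy_i\delta_{t_i}$ kills $\mathbf{P}_n$ but not $\varphi$. Define a harmonic cocycle by
\[
\nu(e)(P):=\sum_{t_i\in U_e}y_iP(t_i).
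\]

Let $g_{i,j}\in G$ be the map $t\mapsto t_i+p^jt$. Up to orientation, all but finitely many of the edges in the support of $\nu$ are of the form $g_{i,j}e_*$ with $j$ large, and for these
\[
(g_{i,j}^{-1}\nu)(e_*)(P)=p^{jm}y_iP(0).
\]
The stabilizer of $\{e_*,\bar e_*\}$ being compact, $(g\nu)(e_*)\to0$ as $g\to\infty$. Hence $\nu\in\mathcal{D}$, and the same decay holds at any other edge.

The sums of Proposition \ref{AVV} show that $\mu_\nu=\sum_iy_i\delta_{t_i}$. Since $\tau_a^jz_0\to a$,
\[
\lambda_a(\nu)=\sum_iy_i(t_i-a)^n\big(\log(t_i-a)-\log(t_i-z_0)\big).
\]
Using $\sum_aw_aP_a=0$ we get $\lambda(\nu)=\sum_iy_i\varphi(t_i)\neq0$.
\end{proof}

\begin{remark}
Functions such as $\varphi$ appear in Breuil's description \cite{Br} of the Banach representation attached to a weight and an $\LL$-invariant, and Lemma \ref{obstruction} is an elementary version of part of that theory.
\end{remark}

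\subsection{Poincar\'e series}

It remains to place many copies of $\nu$ on the quotient graph, far from each other.

\begin{proof}[Proof of Theorem \ref{rank} (iii)]
Normalize $\nu$ so that $\lambda(\nu)=1$. By Lemma \ref{test} and \eqref{weak} there is an integer $R$, independent of $\Gamma$, such that
\[
|\lambda(g\nu)|\leq1/p\qquad\text{whenever}\quad\dist(v_*,gv_*)>R.
\]
Choose a maximal family of $R$-free vertices $g_1v_*,\dots,g_sv_*$ whose orbits are at mutual distance greater than $R$. By maximality, $3p^Rs\geq h-h_R$.

The series $c_j:=\sum_{\gamma\in\Gamma}\eps(\gamma)\,\gamma g_j\nu$ converges on every edge, and its partial sums have norm at most $\|\nu\|$. It defines an element of $S_k(\Gamma,\eps)$, and by \eqref{weak}
\[
\lambda(g_i^{-1}c_j)=\sum_{\gamma\in\Gamma}\eps(\gamma)\,\lambda(g_i^{-1}\gamma g_j\nu)\equiv\delta_{ij}\pmod p.
\]
The $s$ forms $c\mapsto\lambda(g_i^{-1}c)$ are thus linearly independent on $S_k(\Gamma,\eps)$. They vanish on $S_k^0(\Gamma,\eps)$ by Lemma \ref{obstruction}, whence $r_k(\Gamma,\eps)\geq s$.
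\end{proof}

\section{Applications}\label{S5}

\subsection{Definite quaternion algebras}

Let $N>1$ be square-free and prime to $p$. If $N$ has an odd number of prime factors put $N^+:=1$; otherwise let $N^+$ be its largest prime factor. Write $N=N^+N^-$. Let $\mathcal{B}$ be the definite quaternion algebra over $\Q$ of discriminant $N^-$ and let $\mathcal{R}\subset\mathcal{B}$ be an Eichler order of level $N^+$. A splitting of $\mathcal{B}$ at $p$ makes
\[
\Gamma:=\mathcal{R}[1/p]^\times/\Z[1/p]^\times
\]
a discrete cocompact subgroup of $G$. Let $\Gamma^+$ be the subgroup of index two formed by the elements whose reduced norm has even valuation at $p$.

We shall need the following consequences of the Jacquet-Langlands correspondence and the \v{C}erednik-Drinfeld theorem, which underlie Teitelbaum's definition; cf.\,\cite{Te}, \cite{BDI} and \cite{Gf}.
\begin{itemize}
\item The Hecke module $S_k(\Gamma^+,1)$ is isomorphic to the $pN^-$-new subspace of $S_k(\Gamma_0(pN))$, with coefficients in $\C_p$. It is the direct sum of the spaces $S_k(\Gamma,\eps)$ for the two characters $\eps$ of $\Gamma/\Gamma^+$, and these correspond to the two signs of $a_p$.
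\item Summing a cocycle along the path from $v_*$ to $\gamma v_*$ defines an isomorphism $\kappa^{\ord}:S_k(\Gamma^+,1)\to H^1(\Gamma^+,\mathbf{V}_n)$. The \emph{$\LL$-operator} $(\kappa^{\ord})^{-1}\kappa^{\log}$ acts on the cocycle $c_f$ of a newform $f$ by the scalar $\LL(f)$, up to a sign which depends only on conventions.
\end{itemize}

\begin{lemma}\label{vanishing}
Let $f$ be a newform with $c_f\in S_k(\Gamma,\eps)$. If $\LL(f)=0$, then $c_f\in S_k^0(\Gamma,\eps)$.
\end{lemma}

\begin{proof}
By \eqref{kappa}, $c_f$ has a $\Gamma^+$-equivariant primitive $F$. For $\gamma\in\Gamma$, the function $z\mapsto\eps(\gamma)\gamma F(\gamma^{-1}z)$ is again a primitive of $c_f$, by \eqref{equiv}. The average of these functions over $\Gamma/\Gamma^+$ is an equivariant primitive.
\end{proof}

The quotient graphs are well known to have few short cycles. We recall the argument.

\begin{lemma}\label{free}
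For fixed $p$ and $R$ we have $h_R/h\to0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
A vertex $v$ determines a maximal order of $\mathrm{M}_2(\Q_p)$, whose intersection with $\mathcal{R}[1/p]$ is an Eichler order $\mathcal{R}_v$ of level $N^+$. By strong approximation, $\Gamma\backslash\mathcal{V}$ is the set of right ideal classes of $\mathcal{R}$, and the $\mathcal{R}_v$ are their left orders. Eichler's mass formula \cite[Ch.\,V]{Vi} gives
\begin{equation}\label{mass}
h\geq\frac1{12}\prod_{\ell\mid N^-}(\ell-1)\prod_{\ell\mid N^+}(\ell+1).
\end{equation}

Suppose that $\dist(v,\gamma v)=j\leq R$ with $\gamma\neq1$. Then $\gamma$ is represented by a non-scalar element of $\mathcal{R}_v$ of reduced norm $p^j$. So some imaginary quadratic order $\mathcal{O}$, of discriminant at most $4p^R$ in absolute value, embeds optimally in $\mathcal{R}_v$. By Eichler's formula for the number of optimal embeddings \cite[Ch.\,III, \S5]{Vi}, a given $\mathcal{O}$ does so for at most $2^{\omega(N)}\#\mathrm{Pic}(\mathcal{O})$ orbits, where $\omega(N)$ is the number of prime factors of $N$. Hence $h_R=O_{p,R}(2^{\omega(N)})$, which is $o(h)$ by \eqref{mass}.
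\end{proof}

\subsection{The case of newforms of square-free level}

We can now bound the proportions introduced in \eqref{rho}.

\begin{theorem}\label{main}
For every prime $p$, every even $k\geq2$ and every sign $w$ we have $\rho(p,k,w)>0$. Moreover
\[
\rho(p,2,w)\geq\max\Big\{\frac{2}{10^7p^8(p+1)},\ \frac{2}{\pi\sqrt{p+1}}-\frac5{p+1}\Big\}.
\]
In particular $\rho(p,2,w)\geq C/\sqrt p$ for an absolute constant $C>0$.
\end{theorem}

\begin{proof}
Let $\eps$ be the character corresponding to $w$. We claim that, as $N\to\infty$,
\begin{equation}\label{new}
\#\mathcal{F}_k^w(N)=\dim S_k(\Gamma,\eps)+o(h).
\end{equation}
If $N^+=1$ there is no error term. Otherwise the error comes from the forms which are old at the prime $N^+$. It is at most twice the number of newforms of level $pN^-$, which is $O_{p,k}(\prod_{\ell\mid N^-}(\ell-1))$ by the usual dimension formula. By \eqref{mass} this is $O_{p,k}(h/N^+)$. The largest prime factor of a square-free integer tends to infinity with the integer, so \eqref{new} follows.

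The cocycles $c_f$ are linearly independent. By Lemma \ref{vanishing}, at most $\dim S_k^0(\Gamma,\eps)$ of the forms in $\mathcal{F}_k^w(N)$ have $\LL(f)=0$. Together with \eqref{new} this yields
\[
\#\{f\in\mathcal{F}_k^w(N):\LL(f)\neq0\}\geq r_k(\Gamma,\eps)-o(h).
\]
On the other hand, \eqref{dim} and Lemma \ref{free} give
\[
\#\mathcal{F}_k^w(N)\leq\tfrac12(k-1)(p+1)h+o(h).
\]
The theorem now follows from Theorem \ref{rank} and Lemma \ref{free}. For $p=2$ the second term of the maximum is negative, so that part (ii) is not needed.
\end{proof}

\begin{remark}
The arguments of \S\ref{S3} apply without change to any branch of the logarithm. Changing the branch adds one and the same arbitrary constant to all the $\LL$-invariants. In weight two, the bounds of Theorem \ref{main} therefore also hold for the proportion of forms with $\LL(f)\neq a$, for any $a\in\C_p$, which may depend on $N$.
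\end{remark}

\subsection{The case of Mumford curves}

Finally, let $\Gamma\subset G$ be any torsion-free discrete cocompact subgroup. Then $\Gamma\backslash\Hp$ is a Mumford curve of genus $g=1+\frac12(p-1)h$, whose Jacobian is the quotient of $\mathbb{G}_m^g$ by the lattice spanned by the rows of a period matrix $(q_{ij})$; cf.\,\cite{MD}. In the bases given by free generators of $\Gamma$, the matrix of the map \eqref{kappa} for $k=2$ is $\pm(\log q_{ij})$. Its rank is thus $r_2(\Gamma,1)$, and parts (i) and (ii) of Theorem \ref{rank} give the following.

\begin{corollary}
There is an absolute constant $C'>0$ such that, if the graph $\Gamma\backslash\mathcal{T}$ has girth at least $75$, then the matrix $(\log q_{ij})$ has rank at least $C'g/\sqrt p$.
\end{corollary}

\end{document}
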